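# The k-in-a-tree problem is polynomial for every fixed k

Claude

*Autonomous unpublished manuscript*

**Abstract.** The k-in-a-tree problem asks whether a graph has an induced tree containing k given vertices. Chudnovsky and Seymour solved it in polynomial time for k = 3, and its complexity has been open for each fixed k ≥ 4. We give a deterministic polynomial-time algorithm for every fixed k, on all graphs.

## 1. Introduction

Let G be a finite simple graph with n vertices, and let X be a set of k ≥ 2 *terminals*. A *solution* is an induced tree of G containing X.

**Previous results.** For k = 3, Chudnovsky and Seymour [2] decide whether a solution exists in time $O(n^4)$. Lai, Lu and Thorup [8] improved this to near-linear time. Three-in-a-tree is a standard subroutine for detecting induced subgraphs. The similar problem of finding an induced *path* through three vertices is NP-complete [1].

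Derhy and Picouleau [3] proved that k-in-a-tree is NP-complete when k is part of the input, and asked about k = 4. The problem is listed as open for every fixed k ≥ 4 in [8]; see also [7]. To our knowledge, polynomial algorithms for k ≥ 4 were known only in special classes. These include:

- triangle-free graphs when k = 4 [4];
- graphs of girth at least k [10];
- claw-free graphs [5], AT-free graphs [6] and (theta, wheel)-free graphs [12].

**New result.** We settle the general problem.

**Theorem 1.** *There is a deterministic algorithm that finds an induced tree containing k given vertices of an arbitrary n-vertex graph, or reports that none exists, in time $n^{2^{O(k\log k)}}$.*

The exponent must grow with k, since the Exponential Time Hypothesis excludes time $n^{o(k)}$ [7]. We have not optimized it.

Theorem 1 follows from a structural statement. A solution T is *pruned* if all its leaves are terminals. Let K consist of the terminals and the vertices of degree at least three in T. The components of T − K are paths, called *threads*. We have |K| < 2k, and there are fewer than 2k threads. A vertex is *essential* if it belongs to every solution.

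We write [a,b], (a,b) and [a,b) for closed, open and half-open subpaths of a given path, and N[S] for the closed neighbourhood of S.

**Theorem 2.** *There is $\gamma=2^{O(k\log k)}$ with the following property. Let e, e′ be distinct essential vertices on a thread P of a pruned solution T. Then there is a set S with $\{e,e'\}\subseteq S\subseteq V(T)$ and $|S|\le\gamma$ such that G − N[S] has no path between (e,e′) and P − [e,e′].*

**Method and credit.** We start from the key idea of Lévêque, Maffray and Trotignon [9, Section 5] for graphs with no induced subdivision of $K_4$. They grow a maximal line graph and examine how other vertices attach to it. A nonlocal attachment must end on edges, since any other attachment creates the forbidden subgraph. Attachments ending on edges enlarge the structure, so maximality yields a cutset. They trace the method to Conforti and Cornuéjols, and related growth arguments appear in [2, 8].

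We grow a maximal structure of edge attachments around the threads of T. Our forbidden subgraph is a solution that omits an essential vertex. Vertices attached to several threads obstruct the growth, and we handle them by induction on the number of threads. One of our rerouting moves is a form of Pósa rotation [11]. The balancing of boundaries in Section 2 follows Robertson and Seymour [13]. The proofs use no external results.

## 2. The algorithm, assuming Theorem 2

Let $V(G)=[n]=\{1,\dots,n\}$, and give vertex i weight $2^i$. Suppose that a solution exists, and let T be the unique lightest one. It is pruned. For 0 ≤ t ≤ n put
$$G_t=G\big[[t]\cup V(T)\big].$$
Every vertex e > t of T is essential in $G_t$, because a solution of $G_t$ omitting e would be lighter than T.

A *guard set* is a set S with K ⊆ S ⊆ V(T). The forest T − S then consists of fewer than |S| paths, attached to S only at their ends. Hence
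$$|N[S]\cap V(T)|\le 3|S|,\quad\text{and } T-N[S]\text{ has fewer than }|S|\text{ components.}\tag{1}$$
Put ρ = 5kγ and r = 6ρ + 1.

**Lemma 3.** *For every t and every R ⊆ V(T) there is a guard set $S_1$ of size at most ρ such that each component of $G_t-N[S_1]$ is contained in [t] or contains at most |R|/2 vertices of R.*

*Proof.* Let B(S) be the component of $G_t-N[S]$ containing more than |R|/2 vertices of R, or ∅ if there is none. Enlarging S can only shrink B(S).

Consider a thread whose vertices larger than t are $e_1,\dots,e_q$ in order, with q ≥ 1. Put $S^1=\{e_1\}$. For i ≥ 2, obtain $S^i$ by applying Theorem 2 to $e_1,e_i$ in $G_t$. Each $B(S^i)$ is disjoint from $\{e_1,\dots,e_i\}$ or from $\{e_i,\dots,e_q\}$.

Take the largest i for which the first alternative holds; it holds for i = 1. If i = q, choose $S=S^q$. Otherwise choose $S=S^i\cup S^{i+1}$. In both cases B(S) contains none of $e_1,\dots,e_q$. Let $S_1$ be the union of K and the sets chosen for all threads. ∎

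A *t-region* is a component C of $G_t-N[S]$ with C ⊆ [t], where S is a guard set of size at most r. Such a C is also a component of G[[t]] − N[S]. So the regions belong to a polynomial-size family that can be listed without knowing T.

**Lemma 4.** *If t ≥ 1 and C is a t-region, then V(T) ∩ C is covered by at most 6r vertices of T together with at most 2r (t−1)-regions.*

*Proof.* Let S define C, and put $S'=S\cup(\{t\}\cap V(T))$. Apply Lemma 3 to t − 1 and S′ to obtain $S_1$. Then $|S'\cup S_1|\le 2r$. By (1), it suffices to cover each component Q of $T-N[S'\cup S_1]$ that meets C by one (t−1)-region.

Let D be the component of $G_{t-1}-N[S_1]$ containing Q. If D ⊆ [t−1], use D. Otherwise put
$$S_D=(N[S_1]\cap V(T))\cup(S'\cap D).$$
This is a guard set of size at most 3ρ + (r+1)/2 = r. It is contained in $N[S'\cup S_1]$, and we use its subset
$$S_2=S_1\cup(S'\cap S_D).$$
This is again a guard set, and Q avoids $N[S_2]$.

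Let C′ be the component of $G_{t-1}-N[S_2]$ containing Q. Then C′ ⊆ D. The vertices of $S'\setminus S_2$ lie in components of $G_{t-1}-N[S_1]$ other than D, so C′ avoids N[S′]. Therefore C′ ⊆ C. Also t ∉ C′, since either t ∈ S′ or t is not a vertex of $G_{t-1}$. Thus C′ is a (t−1)-region. ∎

**The algorithm.** A *t-key* is a triple (C,R,π) such that:

- C is a component of G[[t]] − N[S] for some S ⊆ V(G) with |S| ≤ r;
- R ⊆ V(G) ∖ C and |R| ≤ 3r;
- π is a partition of R.

A set F ⊆ C *fits* the key if G[F ∪ R] is a forest whose components all meet R and partition R as π.

For a family $\mathcal F$ of vertex sets, let $\mathcal F^+$ consist of all unions of at most 2r members of $\mathcal F$ and at most 6r single vertices. Start with $\mathcal F_0=\{\emptyset\}$. For t = 1,…,n and each t-key (C,R,π), put into $\mathcal F_t$ the lightest fitting set of the form C ∩ F with $F\in\mathcal F_{t-1}^+$, if there is one. Finally, test whether some member of $\mathcal F_n^+$ induces a solution.

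There are $n^{O(r\log r)}$ keys, so the running time is $n^{r^{O(1)}}=n^{2^{O(k\log k)}}$.

**Correctness.** Any output is a solution. Conversely, suppose that T exists. We show by induction on t that $V(T)\cap C\in\mathcal F_t$ for every t-region C. There are no 0-regions.

Let S define C. Put F = V(T) ∩ C and R = N[S] ∩ V(T), and let π be the partition of R given by the components of T[F ∪ R]. Then F fits (C,R,π). By Lemma 4 and induction, F is among the sets examined for this key.

Suppose that F′ also fits. There are no edges between C and V(T) ∖ (F ∪ R). Replacing F by F′ in T therefore preserves connectivity. It also preserves the number of edges minus the number of vertices. So the result is a solution. By the choice of T, the set F is the lightest fitting set, and the algorithm stores it.

Finally, every component of G − N[K] is an n-region. By (1), $V(T)\in\mathcal F_n^+$. This proves Theorem 1 from Theorem 2.

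## 3. Rerouting forests

The rest of the paper proves Theorem 2. We will move an active vertex through the graph while maintaining a forest with at most two components.

A *system* is a graph G with m disjoint induced paths, called *lanes*, with no edges between different lanes. The other vertices are *outer*. We require that no outer vertex is adjacent to one of the first two or last two vertices of a lane. We number each lane consecutively from left to right.

A *forest over G* is a forest H consisting of vertices of G and additional *foreign* vertices, such that:

- each edge of H between vertices of G is an edge of G;
- each lane edge with both ends in H belongs to H;
- no foreign vertex is joined to an internal vertex of a lane.

An edge of G is *pending* if it has both ends in H but is not an edge of H. The words "adjacent" and "neighbour" refer to G; otherwise we write "H-neighbour".

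A *state* (H,u,d) consists of a forest H over G, an outer vertex u of H, called *active*, and a vertex d of H that is foreign or is a lane end. Every component of H must contain u or d.

A *modification* of H is a forest over G that contains all outer vertices of H. It must have the same lane ends, the same foreign vertices, and the same edges at foreign vertices as H. Lane vertices are always added together with their lane edges.

We use three elementary operations on states.

**Grafting.** A pending edge ua, with a on a lane, is *graftable* if a has no outer H-neighbour and each of a − 1, a + 1 that is present in H has degree at most two there.

Root the component of u at u, and the other component, if any, at d. The parent of a is a ± 1. It is not a root, so a is its only child. Delete this parent and add the edge ua. The result is a state, and no lane vertex has increased its degree. Other graftable edges remain graftable or lose an end. Thus we can *graft* any set of graftable edges at u, after which none of them is pending.

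**Clearing.** Let J be a subpath of the interior of a lane. Suppose that no vertex of J has an outer H-neighbour, and that some vertex of J, or a lane neighbour of J, is absent from H. Then J ∩ H consists of pendant paths. Deleting them leaves a state.

**Turning.** Let J be a lane subpath contained in H whose internal vertices have no outer H-neighbours. Cut J by deleting some consecutive internal vertices. Its component splits into a left side and a right side.

We can join u to one side by an edge so that the result is a forest in which every component contains d or the other side. Indeed, if J was in the component of u, choose the side not containing u. Otherwise choose the side containing d. This choice does not depend on where J is cut. We say that J *turns right* if u is to be joined to the left side, and *turns left* otherwise.

Now fix two sets A and W of outer vertices, not necessarily disjoint. A state (H,u,d) *can be finished* if H has a modification H′ with no pending edges and no new vertices in W, such that one of the following holds:

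- **(F1)** H′ contains exactly one vertex v of A, and (H′,v,d) is a state.
- **(F2)** H′ is connected and contains no vertex of A.

An *initial state at w* is a state (H,w,d) in which w is the only outer vertex and has no H-neighbour on a lane. A vertex w ∈ W is *winning* if every initial state at w can be finished.

A *frame* is a tree T over G containing all lanes and no outer vertex. The pair (A,W) is *blocked*, with respect to T, if (G ∪ T) − W has no induced tree containing all foreign vertices of T and exactly one vertex of A.

A *T-tree* is a subtree of (G ∪ T) − W that contains all foreign vertices of T and all edges of T between its own vertices. For a tree H, write (H,u,∗) for the state obtained by adding a new isolated foreign vertex as d. Such a state can only be finished by (F1). Consequently:

**Observation 5.** *If (A,W) is blocked and H is a T-tree, then no state (H,u,∗) can be finished.*

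Define φ(0) = 0 and $\varphi(m)=66m^3+2m^2\varphi(m-1)$. Thus $\varphi(m)=2^{O(m\log m)}$.

**Proposition 6.** *Let (A,W) be blocked in a system G with m lanes. Then some vertex of W is winning, or there is a set S of at most φ(m) lane vertices such that G − N[S] has no A–W path.*

## 4. A maximal structure of edge attachments

We construct distinct outer vertices $v_1,v_2,\dots$ outside W. Each has at most one *foot*, a pair of consecutive lane vertices both adjacent to it. The first foot placed on a lane is its *base*, and the owner of that foot is the *anchor* of the lane.

At stage j, when $v_1,\dots,v_j$ have been chosen, we use the following terms.

- The *span* of a lane with a base is the smallest subpath containing all feet on that lane and the two lane neighbours of the base.
- A foot is *exposed* if it contains an end of a span. Its owner is then also called exposed. Bases are never exposed.
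- $Z_j$ consists of the spans and $v_1,\dots,v_j$, with the exposed feet and exposed vertices removed.
- $M_j$ consists of the lane vertices within distance two, along their lane, of a base or an exposed foot.

In particular $Z_0=M_0=\emptyset$.

An outer vertex $u\notin\{v_1,\dots,v_j\}$ is *j-admissible* if it has no neighbour in $M_j$ and one of the following holds:

- u ∈ A;
- u has a neighbour in $Z_j$, and for every exposed $v_\ell$ adjacent to u, it has a neighbour in $Z_{\ell-1}$.

If the neighbours of such a vertex u on some lane, outside $Z_j$, are exactly two consecutive vertices, we call them a *foot* of u.

Suppose that some j-admissible vertex outside W has no lane neighbours outside $Z_j$, or that these neighbours form a single foot. Then choose it as $v_{j+1}$. Let s be the stage at which no further choice is possible.

A new foot lies outside the old span, at distance at least three from all earlier feet on its lane. This gives the following facts.

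- **(G1)** The sets $Z_j$ increase with j and meet each lane in a subpath, possibly empty. If a lane vertex a is in $Z_j\setminus M_j$, then $a\pm1\in Z_j$.
- **(G2)** If $v_h\in Z_j$ has a foot, then that foot and its two lane neighbours lie in $Z_j$.
- **(G3)** The ends of the spans lie in $M_j$. There are at most 2m exposed vertices, and $|M_j|\le18m$.

A state (H,u,d) is a *j-state* if:

- **(S1)** u is j-admissible, H contains none of $v_1,\dots,v_j$, and H − u contains no vertex of A.
- **(S2)** The pending edges are exactly the edges of G from u to $Z_j\cap V(H)$. No outer vertex of H − u has a neighbour in $Z_j$.
- **(S3)** For each $v_\ell$ exposed at stage j, the vertices of its foot have degree at most two in H. At most one outer vertex of H − u is adjacent to $v_\ell$ or to a vertex of its foot.

Lane vertices are allowed to be absent from H.

**Lemma 7.** *Every j-state can be finished.*

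*Proof.* Use induction on j. All pending edges are graftable by (S2) and (G1). If u ∈ A, graft them all to obtain (F1). This covers j = 0.

Otherwise, let i ≤ j be least such that u has a neighbour in $Z_i$. We will either obtain (F2), or modify the state so that:

- the active vertex is some $v_h$ with h ≤ i, and it is the only new outer vertex;
- the pending edges are exactly those from $v_h$ to the present vertices of $Z_{h-1}$;
- no lane vertex newly acquires degree greater than two.

Such a state is an (h−1)-state, so induction applies. Indeed, (S1) is clear, and (S2) follows from the choice of i. For (S3), let $v_\ell$ be exposed at stage h − 1. If it is not exposed at stage j, then among the old outer vertices only u can be adjacent to it or its foot. If it is still exposed, then u is adjacent to neither, by admissibility and because ℓ < i. The old condition (S3) then applies.

**Case 1: u has no lane neighbour in $Z_i$.** Then u is adjacent to some $v_h\in Z_i$. Graft all pending edges. Add $v_h$ with the edge $uv_h$, and make $v_h$ active. By (S2) it has no other outer neighbour in H. By (G2), the pending edges to its foot, if any, are graftable. Graft them.

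**Case 2: u has a lane neighbour in $Z_i$.** This neighbour lies outside $Z_{i-1}\cup M_j$. Hence $v_i$ has a foot on that lane, and the foot is not the base. By symmetry, assume that this foot {f−1,f} lies to the right of the base {c−1,c}. The anchor is in $Z_{i-1}$, so it has no outer neighbour in H. Let a be the first neighbour of u to the right of c. Then
$$c+3\le a\le f-2,\qquad [c-1,f-2]\subseteq Z_i.$$

At most one outer vertex of H has a neighbour in $\{v_i,f-1,f\}$. If $v_i\in Z_j$, only u can. If $v_i$ is exposed at stage j, then u cannot, by admissibility and the choice of i, and (S3) applies. Call this outer vertex p, if it exists.

Let g + 1 be the first of f − 1, f that has an outer H-neighbour. If neither has one, put g = f. If g < f, then $v_i$ is exposed at stage j, so a ≤ f − 4. In all cases a < g, and no vertex of [c−1,g] has an outer H-neighbour.

Graft all pending edges except those to [a,g]. There are three subcases.

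*Case 2a: some vertex of [c−1,g+1] is absent.* Clear [c−1,g]. Add the path [c,a], join u to a, and attach the anchor to c. Make the anchor active.

*Case 2b: [c−1,g+1] is present and turns left.* Let b be the last neighbour of u in [a,g]. Delete [c,b−1], join u to b, and attach the anchor to c − 1. Make the anchor active.

*Case 2c: [c−1,g+1] is present and turns right.* Delete [a+1,g] and join u to a. The resulting forest has no pending edges. Let C be the component of g + 1. Any other component contains d. We now add $v_i$ to C and make it active, except in one situation that gives (F2).

Suppose first that g < f. By (S3), the vertex g + 1 is now a leaf attached to p, and the other vertex of the foot is absent. If p is adjacent to $v_i$, delete g + 1 and attach $v_i$ to p. Otherwise attach $v_i$ to g + 1.

Now suppose that g = f. No outer vertex of H − u is adjacent to f, because f was present and had no outer H-neighbour. Use the first applicable rule.

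1. If p ∈ C and p is adjacent to $v_i$, attach $v_i$ to p.
2. If u is not adjacent to f, restore f and attach $v_i$ to it. If p exists and is adjacent to $v_i$, add that edge too. It joins two different components.
3. If u ∉ C, restore f and add uf. The forest becomes connected and has no pending edges. This is (F2).
4. Otherwise p = u ∈ C, and u is adjacent to f but not to $v_i$. Here $v_i\in Z_j$, so $f+1\in Z_j$ by (G2). Thus f + 1 had degree at most two and is now a leaf. Delete it and add the path $u,f,v_i$.

In every case the required properties hold. ∎

The next lemma is the counterpart of the attachment lemmas in [9].

**Lemma 8.** *Let u be s-admissible.*

*(a) If u ∈ W, then u is winning.*

*(b) If u ∉ W and (A,W) is blocked, then on each lane the set of neighbours of u outside $Z_s$ is empty or is a foot.*

*Proof.* (a) In an initial state at u, graft all edges from u to lane vertices outside $Z_s$. This gives an s-state, so Lemma 7 applies.

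(b) Suppose that this fails on some lane. Let a ≤ b be the extreme neighbours of u on that lane outside $Z_s$. Then b ≠ a + 1. Delete (a,b) from the frame T, and add u joined to a and b. This gives a T-tree H. In (H,u,∗), graft the edges from u to the other lanes outside $Z_s$. We obtain an s-state. By Lemma 7 it can be finished, contrary to Observation 5. ∎

## 5. Proof of Proposition 6

Use induction on m. The argument includes m = 0, where there are no classes below and no recursive calls. Assume that no vertex is winning. In this section, spans and exposed vertices refer to the final stage s unless stated otherwise.

### Classes

Let U be the set of s-admissible vertices. By Lemma 8 and maximality, U is disjoint from W, and each vertex of U has feet on at least two lanes.

For an ordered pair (y,z) of distinct lanes, let $U_{yz}$ be the set of vertices of U with feet on both. If it is nonempty, choose members $v^-_{yz}$ and $v^+_{yz}$ whose feet on y are leftmost and rightmost. Call these vertices *extreme*. Let $J_{yz}$ be the smallest subpath of y containing these two feet. Every vertex of $U_{yz}$ has its foot on z inside $J_{zy}$.

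Let $S_0$ be the union of:

- $M_s$;
- $M_{\ell-1}$ for every exposed $v_\ell$;
- the lane vertices within lane distance two of any foot of an extreme vertex.

Then $|S_0|\le18m+36m^2+12m^3\le66m^3$. Let O be the set of outer vertices outside $N[S_0]\cup\{v_1,\dots,v_s\}$.

We define at most $2m^2$ subsets A′ of O, called *classes*. They may overlap. Each comes with a lane z, a subpath I of z, and a set Y of lane vertices.

**Type 1**, for each nonempty $U_{yz}$. Let $A'=O\cap U_{yz}$ and $I=J_{zy}$. Let Y be the set of lane vertices in $Z_s$.

**Type 2**, for each exposed $v_\ell$. Let A′ consist of the vertices of O ∖ U that are adjacent to $v_\ell$ and have no neighbour in $Z_{\ell-1}$. Let I be the foot of $v_\ell$, let z be its lane, and let Y = ∅.

**Type 3**, for each nonempty $U_{yz}$. Let A′ consist of the vertices of O that are in no class of type 1 or 2 and have a neighbour in $J_{yz}\cup\{v^-_{yz},v^+_{yz}\}$. Let $I=J_{zy}$ and $Y=J_{yz}$.

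Let D be the set of vertices of O in no class. The definition of admissibility gives the following.

- **(C1)** Every vertex of O ∩ A lies in U. Every vertex of O with a neighbour in $Z_s\cup\{v_1,\dots,v_s\}$ lies in a class of type 1 or 2. Classes of types 2 and 3 are disjoint from A.
- **(C2)** D is disjoint from A. It has no neighbours in the spans, in the paths $J_{yz}$, among the $v_i$, or among the extreme vertices.

### A smaller system for each class

Fix a class A′ with its z, I and Y. Let G′ be the system with all lanes except z, and with outer vertices D ∪ A′. Its edges are those of G on these vertices, except the edges between A′ and Y. The tree T is a frame for G′ when the vertices of z are regarded as foreign.

Let W′ consist of the vertices of D ∪ A′ that belong to W or have a neighbour on z outside I ∪ Y. In type 1 we have A′ ∩ W′ = ∅, and in the other types Y is disjoint from z. So no vertex of W′ has a neighbour in Y ∩ z.

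A *handover state* is a state (H,u,d) over G such that u ∈ A′, all other outer vertices are in D, and the pending edges are exactly those from u to (I ∪ Y) ∩ V(H).

**Claim 1.** *A handover state can be modified into a j-state, for some j, whose active vertex v ∉ W has a foot in I. No vertex of z is added, and no outer vertex other than v is added. In particular, every handover state can be finished.*

*Proof.* No vertex of I has an outer H-neighbour, and the ends of I lie in $S_0$. So we can first graft the edges from u to I ∖ Y.

In type 1, the result is an s-state with v = u.

In type 2, attach $v=v_\ell$ to u, make it active, and graft the edges to its foot. The result is an (ℓ−1)-state. For (S3), note that the feet exposed at stage ℓ − 1 lie in $S_0$. Also, among the old outer vertices, only u can be adjacent to any $v_i$.

In type 3, write $Y=J_{yz}=[c,f]$. The feet of $v^-=v^-_{yz}$ and $v^+=v^+_{yz}$ on y are {c,c+1} and {f−1,f}. If u is adjacent to some $v\in\{v^-,v^+\}$, graft the edges from u to Y and attach v to u.

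Otherwise, let a ≤ b be the extreme neighbours of u in Y. They lie strictly between the two feet.

- If some vertex of Y is absent, clear Y. Add [b,f−1], join u to b, and attach $v=v^+$ to f − 1.
- If Y is present and turns right, delete [a+1,f−1]. Join u to a, and attach $v=v^+$ to f.
- If Y is present and turns left, delete [c+1,b−1]. Join u to b, and attach $v=v^-$ to c.

In all four situations, make v active and graft the pending edges to its feet. This is possible because these feet and their lane neighbours lie in $S_0$. By (C1) and (C2), the result is an s-state.

The last assertion follows from Lemma 7. ∎

**Claim 2.** *(A′,W′) is blocked in G′.*

*Proof.* Suppose that H is an induced tree of (G′ ∪ T) − W′ containing all foreign vertices and exactly one vertex u of A′. Viewed over G, it is a T-tree, and (H,u,∗) is a handover state. Claim 1 contradicts Observation 5. ∎

**Claim 3.** *No vertex is winning for (A′,W′) in G′.*

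*Proof.* Suppose that w ∈ W′ is winning. Call a state (H,w,d) over G *prepared* if w is its only outer vertex, and the H-neighbours of w on lanes are exactly its neighbours in (z − I) ∩ H.

When z is regarded as foreign, a prepared state is an initial state in G′. So it can be finished there, without changing H ∩ z. The new outer vertices avoid W′. Hence the new vertices in D have no neighbours on z. If w ∈ A′, then w remains the unique vertex of A′. Viewed over G, the outcome is therefore one of:

- **(i)** a handover state;
- **(ii)** a tree with no pending edges, all of whose outer vertices are in D.

In either case, the prepared state can be finished for (A,W) in G.

Suppose that w ∈ W. Any initial state at w in G becomes prepared after grafting the edges from w to z − I. So w is winning in G, a contradiction.

Thus w ∉ W, and w has a neighbour in z − I. Let a ≤ b be its extreme neighbours on z. By symmetry, assume that a lies to the left of I.

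If b lies to the right of I, delete (a,b) from T and add w joined to a and b. This gives a T-tree H with (H,w,∗) prepared, contrary to Observation 5.

So w has no neighbour to the right of I. Let d be the right end of z. Delete (a,d) from T and attach w to a. This gives a prepared state with two components. In each outcome we construct a T-tree H′ such that (H′,v,∗) is a j-state. This contradicts Lemma 7 and Observation 5.

*Outcome (ii).* In type 2, take $v=v_\ell$ and j = ℓ − 1. In the other types, take $v=v^+_{yz}$ and j = s. Let {c−1,c} ⊆ I be the foot of v on z. No outer vertex of the current tree is adjacent to v or has a neighbour in [c,d). Add [c,d), attach v to c, and graft the edges from v to its other feet. This gives H′.

*Outcome (i).* Let u be the active vertex of the handover state. Claim 1 gives a j-state with active vertex v, in which (a,d) is still absent. If its forest is connected, take it as H′.

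Otherwise, its two components contain v and d respectively. Let {c−1,c} ⊆ I be the foot of v on z. Apart from v, the only outer vertex of the forest that can have a neighbour in [c,d) is u, and this can happen only in type 3.

If it does not happen, add [c,d) and the edge vc. If it does, let a′ ≤ b′ be the extreme neighbours of u in [c,d). Both are larger than c.

- If u is in the component of v, add [b′,d) and the edge ub′.
- If u is in the component of d, add [c,a′] and the edges vc and ua′.

Each operation joins the two components. The added vertices have degree two, and the only new pending edges go from v to $Z_j$. This gives H′. ∎

### The separator

By Claims 2 and 3 and induction, each class has a set S′ of at most φ(m−1) lane vertices such that G′ − N[S′] has no A′–W′ path. Let S be the union of $S_0$ and all these sets. Then |S| ≤ φ(m).

Suppose that Π is a path from A to W in G − N[S]. Let Q be the union of the spans, the paths $J_{yz}$, the vertices $v_i$, and all classes. The first vertex of Π is in Q by (C1). Let u be its last vertex in Q. All later outer vertices of Π belong to D.

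We claim that u belongs to a class. Otherwise u is a lane vertex or some $v_i$. It is then not in W, so it has a successor on Π. By (C2), this successor is not outer. It cannot be a lane vertex outside Q either. Indeed, the lane neighbours of each $v_i$ lie in the spans, and the ends of all spans and all paths $J_{yz}$ lie in $S_0$. This proves the claim.

So u ∈ A′ for some class. The rest of Π avoids I ∪ Y ⊆ Q. If it enters z, the preceding vertex belongs to W′. If it never enters z, its last vertex belongs to W′. Hence the subpath from u to the first vertex of W′ is an A′–W′ path in G′ − N[S′]. This contradiction proves Proposition 6. ∎

## 6. Proof of Theorem 2

Let $S_1$ consist of K, the vertices e and e′, and the first two and last two vertices of every thread. Then $|S_1|\le11k$.

Form a system $G_0$ whose lanes are the threads other than P. Its outer vertices are the vertices of G outside $V(T)\cup N[S_1]$, and its edges are induced from G. The tree T is a frame, with foreign vertices K ∪ V(P).

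Let A be the set of outer vertices with a neighbour in (e,e′). Let W be the set of outer vertices with a neighbour in P − [e,e′]. Outer vertices outside A ∪ W have no neighbours on P.

**The pair (A,W) is blocked.** Suppose that H is an induced tree of $(G_0\cup T)-W$ containing K ∪ V(P) and exactly one vertex v of A. Then G[V(H)] consists of H and the edges from v to (e,e′).

Root H at v. The vertices of [e,e′] have degree two in H, so by symmetry we may assume that e is an ancestor of e′. Let b be the neighbour of v in (e,e′) closest to e′. Delete [e,b) and add vb. This gives a solution without e, a contradiction.

**No vertex is winning.** Suppose that w ∈ W is winning. Let a ≤ b be its extreme neighbours on P. By symmetry, assume that a < e < e′.

If b > e′, delete (a,b) from T and add w joined to a and b. Call this tree H. In the state (H,w,∗), graft all edges from w to the lanes. This gives a solution without e, a contradiction.

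So b < e′. Delete (a,e′) from T and attach w to a. With d = e′, this is an initial state at w. Finish it. The resulting forest contains X, omits e, and is induced in G. Since e is essential, it is not connected.

Thus (F1) holds, and the two components contain e′ and the unique vertex v of A respectively. Let b′ be the last neighbour of v in (e,e′). Add [b′,e′) and the edge vb′. No other outer vertex of the forest has a neighbour in (e,e′). We again obtain a solution without e, a contradiction.

By Proposition 6, there is a set $S_2\subseteq V(T)$ of size at most φ(2k) such that $G_0-N[S_2]$ has no A–W path. Put $S=S_1\cup S_2$.

Suppose that G − N[S] has a path from (e,e′) to P − [e,e′], and take a shortest one. Its interior is nonempty and avoids P and K. Since T is induced, this interior is an A–W path in $G_0-N[S_2]$, a contradiction.

So Theorem 2 holds with γ = φ(2k) + 11k. This completes the proof of Theorem 1. ∎
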